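\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\kk}{\Bbbk}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\Vect}{\mathsf{Vect}}
\newcommand{\Fun}{\mathsf{Fun}}
\newcommand{\Poly}{\mathsf{Poly}^{\leq d}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\sh}{\mathsf{sh}}
\newcommand{\thick}{\mathsf{thick}}
\newcommand{\type}{\operatorname{type}}
\newcommand{\op}{\mathsf{op}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
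\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{A Hopkins--Smith theorem for Weiss calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The thick tensor ideals of compact $d$-excisive functors of spectra were classified by Arone, Barthel, Heard and Sanders. We solve the corresponding problem in orthogonal, unitary and quaternionic Weiss calculus, where compact objects need not be dualizable: thick ideals of compact $d$-polynomial functors correspond to sequences of $d+1$ chromatic types subject to explicit inequalities. We also compute the Balmer spectrum of compact functors of unbounded degree, for both Day convolution and the pointwise smash product. The main tool is a monoidal form of the Morita equivalence of Barnes, K\k{e}dziorek and Taggart, which exchanges the two products.
\end{abstract}
\maketitle

\section{Introduction}

Let $\kk$ be $\RR$, $\mathbb{C}$ or $\mathbb{H}$, and let $\Vect$ be the $\infty$-category of finite-dimensional inner product spaces over $\kk$ and linear isometric embeddings. Weiss calculus~\cite{Weiss} resolves a functor $F\colon\Vect\to\Sp$ by a tower of polynomial functors
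\[
P_0F\longleftarrow P_1F\longleftarrow P_2F\longleftarrow\cdots .
\]
The $d$-polynomial functors form a stable $\infty$-category $\Poly$, which is symmetric monoidal under localized Day convolution~\cite{Hendrian,BKT}. A basic question about such a category is when one compact object can be built from another by cofibres, retracts and tensor products. In other words, one asks for the thick tensor ideals, or \emph{thick ideals} for short. We fix a prime $p$ and work $p$-locally throughout.

For $d=0$ the answer is the theorem of Hopkins and Smith~\cite{HS}. The \emph{type} of a finite spectrum $X$ is the least $n$ with $K(n)_*X\neq0$, or $\infty$ if $X\simeq0$. The thick subcategories of finite spectra are the categories $\cC_n$ of spectra of type at least $n$, for $0\leq n\leq\infty$. Balmer~\cite{Balmer} recast such classifications as computations of a spectrum of prime ideals.

In Goodwillie calculus, Arone, Barthel, Heard and Sanders~\cite{ABHS} computed the Balmer spectrum and the thick ideals of compact $d$-excisive functors from spectra to spectra. Their primes are detected by the derivatives. They work in analogy with equivariant stable homotopy theory~\cite{BS}, an analogy which has since been developed further in~\cite{BHK}, and they rely on the dualizability of compact objects.

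In Weiss calculus the compact generators are not dualizable~\cite[Remark 2.7]{BKT}. Nor do the derivatives of positive degree detect primes, since they vanish on the unit. To our knowledge the classification has been open for every $d\geq1$. Its solution involves the following functions.

\begin{definition}
Put $\ell=2$ if $\kk=\RR$, and $\ell=1$ otherwise. A function $t$ from $\{0,\dots,d\}$ or $\NN$ to $\NN\cup\{\infty\}$ is \emph{admissible} if the following hold whenever both sides are defined:
\begin{itemize}
\item[(A1)] $t(v+\ell)\leq t(v)$;
\item[(A2)] $t(v+1)\leq t(v)+1$, if $(\kk,p)=(\RR,2)$.
\end{itemize}
A function on $\NN\cup\{\infty\}$ is \emph{admissible} if its restriction to $\NN$ is admissible and
\begin{itemize}
\item[(A3)] $t(v)\leq t(\infty)$ for all sufficiently large $v\in\NN$.
\end{itemize}
\end{definition}

Write $T^U$ for the sphere functor $V\mapsto\Sigma^\infty S^{U\otimes V}$, and $T^v$ when $U=\kk^v$. For compact $F$ the mapping spectrum $\Hom(F,T^v)$ is finite, and we let $\tau_F(v)$ be its type.

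\begin{mainthm}\label{A}
The assignment $t\mapsto\{F\mid \tau_F(v)\geq t(v)\text{ for }0\leq v\leq d\}$ is a bijection between admissible functions on $\{0,\dots,d\}$ and thick ideals of compact $d$-polynomial functors. The prime ideals are the pairwise distinct ideals
\[
\qq_{v,n}=\{F\mid\tau_F(v)\geq n\},\qquad 0\leq v\leq d,\quad 1\leq n\leq\infty .
\]
There is an inclusion $\qq_{v,m}\subseteq\qq_{u,n}$ if and only if $u\leq v$ and either
\begin{itemize}
\item $\ell$ divides $v-u$ and $m\geq n$, or
\item $(\kk,p)=(\RR,2)$, the difference $v-u$ is odd, and $m\geq n+1$.
\end{itemize}
\end{mainthm}

The idea behind the proof is due to Barnes, K\k{e}dziorek and Taggart~\cite{BKT}. They show that the sphere functors generate the polynomial functors, and that the mapping spectra between them are suspension spectra of Stiefel manifolds. From this they obtain a Morita equivalence between $\Vect_{\leq d}$ and its opposite. We use the same computation to change the monoidal structure. Let $\cF$ be the $\infty$-category of compact objects of $\Fun(\Vect,\Sp)$, which we call \emph{finite functors}. It is closed under Day convolution $\circledast$ and under the pointwise smash product $\wedge$.

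\begin{mainthm}\label{B}
The formula $\widehat F(V)=\Hom(F,T^V)$ defines an exact symmetric monoidal equivalence
\[
(\cF,\circledast)^{\op}\simeq(\cF,\wedge)
\]
which interchanges the representable functors and the sphere functors.
\end{mainthm}

This is a topological counterpart of the Fourier transform of Sam and Snowden for $\mathsf{FI}$-modules~\cite{SS}. It turns Theorem~\ref{A} into a question about the values of a functor. The inequalities (A1) and (A2) then come from chromatic Smith theory~\cite{BS,BGH}, and we show that (A2) is sharp by adapting a method of Kuhn and Lloyd~\cite{KL}.

Without a bound on the degree, new primes appear. For $F\in\cF$ put
\[
t_F(v)=\type F(\kk^v),\qquad t_F(\infty)=\type P_0F .
\]
This function turns out to be admissible. By (A1) it has an eventual value $t_F([a])$ on each residue class $[a]\in\mathbb{Z}/\ell$.

\begin{mainthm}\label{C}
The prime ideals of $(\cF,\wedge)$ are the ideals
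\[
\pp_{x,n}=\{F\mid t_F(x)\geq n\},\qquad x\in\NN\sqcup\mathbb{Z}/\ell\sqcup\{\infty\},\quad 1\leq n\leq\infty .
\]
They are pairwise distinct, except that $\pp_{[0],\infty}=\pp_{[1],\infty}$ when $(\kk,p)=(\RR,2)$. The functions $t_F$ are exactly the admissible functions on $\NN\cup\{\infty\}$, and $t\mapsto\{F\mid t_F\geq t\}$ is a bijection from these to the radical thick ideals. The same statements hold for $(\cF,\circledast)$ with $t_{\widehat F}$ in place of $t_F$.
\end{mainthm}

In particular, some smash power of $G$ lies in the thick ideal generated by $F$ if and only if $t_G\geq t_F$. The theorem also determines the topology of the Balmer spectrum, for which the supports $\{\pp_{x,n}\mid t_F(x)<n\}$ are a basis of closed sets. In unbounded degree there are non-radical thick ideals as well, and we do not classify those; see Remark~\ref{nonradical}. Algebraic relatives of Theorems~\ref{A} and~\ref{C} are the computations of Balmer spectra for category algebras~\cite{Xu} and for global representations and $\mathsf{VI}$-modules~\cite{BBPSW}.

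The primes indexed by $\mathbb{Z}/\ell$ are the hardest to control. For these we combine the nilpotence theorem~\cite{DHS} with a splitting result. Write $D_jF$ for the fibre of $P_jF\to P_{j-1}F$, with $D_0F=P_0F$, and put $\sh F(V)=F(V\oplus\kk)$.

\begin{mainthm}\label{D}
If $F$ is a finite functor, then $\sh^mF\simeq\bigoplus_j\sh^mD_jF$ for all sufficiently large $m$.
\end{mainthm}

For representable $F$ this is Miller's splitting of Stiefel manifolds~\cite{Miller}, which holds with an explicit $m$; the use of Weiss calculus for such splittings goes back to Arone~\cite{Arone}. The general statement is an analogue of Nagpal's shift theorem for $\mathsf{FI}$-modules~\cite{Nagpal}.

\section{Finite functors}

Let $c=\dim_\RR\kk$. We write $U\otimes V$ for the real vector space of $\kk$-linear maps $U\to V$. It is covariant in both variables, in $U$ by precomposition with orthogonal projection. It is additive in each variable, and taking adjoints gives a natural isomorphism $U\otimes V\cong V\otimes U$. Put
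\[
R_U=\Sigma^\infty_+\Vect(U,-),\qquad R_m=R_{\kk^m},\qquad T=T^1,\qquad \Aut(j)=\Vect(\kk^j,\kk^j).
\]
Thus $R_0=T^0$ is the constant functor at the sphere spectrum $\mathbb{S}$, and $T^m=T^{\wedge m}$. We identify spectra with constant functors. The functor $T^m$ is $m$-homogeneous~\cite{Weiss}. We use the following results.

\begin{thm}[{\cite[Lemmas 2.4, 2.6 and 3.5, Theorems B and C]{BKT}}]\label{input}
\leavevmode
\begin{enumerate}
\item The compact objects of $\Poly$ form the category
\[
\cF_d=\thick(T^0,\dots,T^d)=\thick(R_0,\dots,R_d).
\]
\item The functor $U\mapsto T^U$ induces equivalences $\Sigma^\infty_+\Vect(U,U')\simeq\Hom(T^U,T^{U'})$.
\item The formula $H(\Theta)(V)=(\Theta\wedge S^{\kk^j\otimes V})_{h\Aut(j)}$ defines an equivalence from $\Sp^{B\Aut(j)}$ to the $\infty$-category of $j$-homogeneous functors.
\item The functor $P_d$ is symmetric monoidal from Day convolution to localized Day convolution.
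\end{enumerate}
\end{thm}

By (1), $\cF$ is the union of the $\cF_d$. It is closed under both products, because $R_j\circledast R_k\simeq R_{j+k}$ and $T^j\wedge T^k\simeq T^{j+k}$. Checking on the generators $T^m$, we see that for $F\in\cF$ the spectra $F(V)$ and $P_0F$ are finite, that $P_jF\in\cF_j$, and that $D_jF\in\thick(T^j)$. Since $H(\Sigma^\infty_+\Aut(j))\simeq T^j$, we have $D_jF\simeq H(\partial_jF)$ for a compact object $\partial_jF$ of $\Sp^{B\Aut(j)}$.

\begin{thm}[Theorem~\ref{B}]
There is an exact symmetric monoidal equivalence $(\cF,\circledast)^{\op}\simeq(\cF,\wedge)$ given by $\widehat F(V)=\Hom(F,T^V)$. It satisfies $\widehat{R_U}\simeq T^U$ and $\widehat{T^U}\simeq R_U$.
\end{thm}

\begin{proof}
The functor $U\mapsto T^U$ is symmetric monoidal from $(\Vect,\oplus)$ to $(\cF,\wedge)$. Regard it as a functor $\Vect^{\op}\to\cF^{\op}$. By the universal property of Day convolution~\cite[\S4.8.1]{HA}, it extends along $U\mapsto R_U$ to an exact symmetric monoidal functor
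\[
\Phi\colon(\cF,\circledast)\longrightarrow(\cF,\wedge)^{\op}.
\]
On representable functors, $\Phi$ induces the map
\[
\Hom(R_{U'},R_U)\simeq\Sigma^\infty_+\Vect(U,U')\longrightarrow\Hom(T^U,T^{U'}),
\]
which is an equivalence by Theorem~\ref{input}(2). The $R_U$ and the $T^U$ each generate $\cF$ as a thick subcategory, so $\Phi$ is an equivalence.

There are equivalences $\Hom(R_U,T^V)\simeq T^V(U)\simeq T^U(V)$, natural in $U$ and $V$. Hence the exact functors $\Phi$ and $F\mapsto\widehat F$ agree on representables, and so on $\cF$. Finally, $\widehat{T^U}\simeq R_U$ by Theorem~\ref{input}(2).
\end{proof}

In particular $\tau_F(v)=t_{\widehat F}(v)$. From now on, ideals of $\cF$ refer to the pointwise product unless we say otherwise, and $\langle F\rangle$ is the thick ideal generated by $F$.

The shift functor $\sh$ is exact and preserves pointwise products. Since $\sh T^j\simeq\Sigma^{cj}T^j$, it preserves $\cF$ and each $\thick(T^j)$, and so it commutes with $D_j$ on $\cF$. The functor $\sh^m$ is restriction along $\sigma\colon V\mapsto V\oplus\kk^m$. Let $\sigma_!$ denote left Kan extension along $\sigma$.

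\begin{lem}\label{shiftlemma}
Let $F\in\cF$ and $m\geq0$.
\begin{enumerate}
\item There are equivalences $\sigma_!R_j\simeq R_{j+m}$ and $\sigma_!\sh^mF\simeq F\wedge R_m$.
\item $R_{m+1}\in\langle R_m\rangle$.
\item There is a map $F(\kk^m)\wedge R_m\to F\wedge R_m$ whose cofibre lies in $\langle R_{m+1}\rangle$.
\end{enumerate}
\end{lem}

\begin{proof}
Left Kan extension takes $R_U$ to $R_{\sigma U}$. Taking orthogonal complements identifies $\sigma$ with the left fibration $\Vect_{\kk^m/}\to\Vect$. Left Kan extension along a left fibration is computed by colimits over the fibres, so
\[
(\sigma_!\sh^mF)(V)\simeq\Sigma^\infty_+\Vect(\kk^m,V)\wedge F(V),
\]
naturally in $V$. This proves (1).

The space $\Vect(\kk,V)$ is the unit sphere of $V$, so there is a cofibre sequence $R_1\to R_0\to T$. Apply $\sigma_!$ and use $T\simeq\Sigma^{-cm}\sh^mT$. We obtain a cofibre sequence $R_{m+1}\to R_m\to\Sigma^{-cm}T\wedge R_m$, which gives (2).

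Since $0$ is initial in $\Vect$, every functor $G$ receives a natural map from the constant functor $G(0)$. The cofibre is exact in $G$. It is zero for $G=R_0$, and it is $R_j$ for $G=R_j$ with $j\geq1$. Hence it lies in $\thick(R_j\mid j\geq1)$ for all $G\in\cF$. Take $G=\sh^mF$ and apply $\sigma_!$. Then (3) follows from (1) and (2).
\end{proof}

\begin{thm}[Theorem~\ref{D}]
If $F\in\cF$, then $\sh^mF\simeq\bigoplus_j\sh^mD_jF$ for all sufficiently large $m$. For such $m$ we also have $F\wedge R_m\simeq\bigoplus_jD_jF\wedge R_m$.
\end{thm}

\begin{proof}
Call a pair $(A,B)$ of finite functors \emph{good} if the connectivity of $\Hom(\sh^mA,\sh^mB)$ tends to infinity with $m$. This property is preserved by suspensions, desuspensions, cofibres and retracts in either variable. By Theorem~\ref{input}(2),
\[
\Hom(\sh^mT^j,\sh^mT^k)\simeq\Sigma^{cm(k-j)}\Sigma^\infty_+\Vect(\kk^j,\kk^k),
\]
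so $(T^j,T^k)$ is good for $j<k$. Hence $(P_{k-1}F,\Sigma D_kF)$ is good for each $k\geq1$. The tower of $F$ is finite, so for large $m$ the functor $\sh^m$ sends all of the connecting maps $P_{k-1}F\to\Sigma D_kF$ to zero. This gives the first splitting. The second follows by applying $\sigma_!$.
\end{proof}

\section{Chromatic types}

In this section we determine which functions occur as $t_F$. A finite $K(n)$-acyclic spectrum is $K(n-1)$-acyclic, and every type is realized by some finite spectrum~\cite{Ravenel}. By the K\"unneth theorem,
\[
t_{F\wedge G}=\max(t_F,t_G),\qquad t_{F\oplus G}=\min(t_F,t_G).
\]
The function $t_T$ is $0$ on $\NN$ and takes the value $\infty$ at $\infty$. The function $t_{R_m}$ takes the value $\infty$ at $v<m$ and the value $0$ elsewhere.

We need two results on compact genuine equivariant spectra $X$, with underlying spectrum $|X|$ and geometric fixed points $\Phi^AX$.
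\begin{itemize}
\item If $A$ is the circle group, then $\type|X|\leq\type\Phi^AX$, by~\cite{BGH}.
\item If $A$ has order $p$, then $\type|X|\leq\type\Phi^AX+1$, by~\cite{BS}.
\end{itemize}

\begin{lem}\label{admissible}
For every $F\in\cF$, the function $t_F$ on $\NN\cup\{\infty\}$ is admissible.
\end{lem}

\begin{proof}
Let a compact Lie group $A$ act on $W\in\Vect$ by $\kk$-linear isometries. Each $\Vect(U,W)$ is a compact smooth $A$-manifold. Hence $U\mapsto\Sigma^\infty_+\Vect(U,W)$ is a functor from $\Vect^{\op}$ to compact genuine $A$-spectra. It extends along $U\mapsto R_U$ to an exact functor $F\mapsto X_F$ on $\cF$. Since $\Vect(U,W)^A=\Vect(U,W^A)$, naturally in $U$, we have
\[
|X_F|\simeq F(W),\qquad \Phi^AX_F\simeq F(W^A).
\]

For (A1), take $W=\kk^v\oplus\kk^\ell$, with the circle acting on the second summand through the standard circle subgroup of $\Aut(\ell)$. For (A2), take $W=\RR^v\oplus\RR$, with the group of order two acting on the second summand by the sign. In both cases $W^A=\kk^v$, and the results above apply. Finally, $P_0F$ is a summand of $F(\kk^v)$ for large $v$ by Theorem~\ref{D}, which gives (A3).
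\end{proof}

The next lemma shows that (A2) is sharp. It uses idempotents of J.~Smith~\cite[Appendix C]{Ravenel} to convert a difference of ranks into a difference of types, as Kuhn and Lloyd do in~\cite{KL}.

\begin{lem}\label{parity}
For each $n\in\NN$ there is a finite functor $E$ such that, for all $v\in\NN$,
\[
t_E(v)=\begin{cases}
n&\text{if $\ell$ divides $v$,}\\
n+1&\text{if $\kk=\RR$, $p=2$ and $v$ is odd,}\\
\infty&\text{if $\kk=\RR$, $p>2$ and $v$ is odd.}
\end{cases}
\]
\end{lem}

\begin{proof}
Let $X$ be a finite spectrum of type $n$. If $\kk\neq\RR$, take $E=X$. Suppose that $\kk=\RR$ and $p>2$, and let $T_+$ be the summand of $T$ on which $\Aut(1)=\{\pm1\}$ acts trivially. The map $-1$ has degree $(-1)^v$ on $S^v$, so $T_+(\RR^v)$ is a sphere for even $v$ and is zero for odd $v$. Take $E=X\wedge T_+$.

Now let $\kk=\RR$ and $p=2$. It is enough to find $E$ such that $E(\RR^v)$ is $K(n)$-acyclic exactly when $v$ is odd. Indeed, for even $v$ we then have $t_E(v)\leq n<t_E(v+1)$, and (A2) forces $t_E(v)=n$ and $t_E(v+1)=n+1$.

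Put $r=2^{n+1}$, let $\Aut(1)$ act antipodally on $S^{r-1}$, and put $B=H(\Sigma^\infty_+S^{r-1})$. This is a finite functor, and $B(\RR^v)$ is the stunted projective space with one cell in each dimension from $v$ to $v+r-1$. If $n=0$, it is rationally acyclic exactly when $v$ is odd, and we take $E=B$.

Let $n\geq1$. The Milnor primitive $Q_n$ has degree $r-1$ and acts on the mod~$2$ cohomology of $B(\RR^v)$ by $Q_nx^i=ix^{i+r-1}$. Let $M_v$ be the homology of $H_*(B(\RR^v);\mathbb{F}_2)$ with respect to $Q_n$. Then $\dim M_v=r$ for even $v$ and $\dim M_v=r-2$ for odd $v$.

The first differential in the Atiyah--Hirzebruch spectral sequence for $K(n)$ is $d_{r-1}=v_nQ_n$, by~\cite{Yagita}. For $B(\RR^v)$ there is no room for later ones, so $K(n)_*B(\RR^v)$ has rank $\dim M_v$. For the smash power $B(\RR^v)^{\wedge N}$, the page following $d_{r-1}$ is $M_v^{\otimes N}\otimes K(n)_*$, with $\Sigma_N$ permuting the factors. By the K\"unneth theorem this page already has the rank of the abutment, so it is the final page.

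Take $N=r(r+1)/2$ and consider the partition $(r,r-1,\dots,1)$ of $N$. All of its hook lengths are odd. Dividing its Young symmetrizer by their product therefore gives an idempotent $\varepsilon\in\mathbb{Z}_{(2)}[\Sigma_N]$. The rank of $\varepsilon$ on the $N$-th tensor power of a free $\mathbb{Z}_{(2)}$-module can be computed over $\mathbb{F}_2$ or over $\mathbb{Q}$. By Schur--Weyl duality it is nonzero exactly when the module has rank at least $r$.

Let $E$ be the summand of $B^{\wedge N}$ cut out by $\varepsilon$. The spectral sequence for $E(\RR^v)$ has final page $\varepsilon M_v^{\otimes N}\otimes K(n)_*$, which vanishes exactly when $v$ is odd.
\end{proof}

\begin{lem}\label{realize}
Every admissible function on $\NN\cup\{\infty\}$ is $t_F$ for some $F\in\cF$. Every admissible function on $\{0,\dots,d\}$ is the restriction of some $t_F$.
\end{lem}

\begin{proof}
Let $t$ be admissible and let $v\in\NN$ lie in its domain. If $t(v)=\infty$, put $F_v=0$. Otherwise let $E$ be given by Lemma~\ref{parity} for $n=t(v)$, and put
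\[
F_v=T\wedge R_v\wedge\sh^vE .
\]
Then $t_{F_v}(u)=\infty$ for $u<v$ and for $u=\infty$, while $t_{F_v}(u)=t_E(u+v)$ for $v\leq u<\infty$. So $t_{F_v}(u)=t(v)$ whenever $u\geq v$ and $u\equiv v$ modulo $\ell$. Moreover, (A1) and (A2) give $t_{F_v}\geq t$ on the domain of $t$.

If the domain is $\{0,\dots,d\}$, take $F=\bigoplus_{v\leq d}F_v$. Otherwise choose $m$ such that, for $v\geq m$, the value $t(v)$ depends only on $v$ modulo $\ell$ and is at most $t(\infty)$. Choose a finite spectrum $X$ of type $t(\infty)$, and take
\[
F=(X\wedge R_m)\oplus\bigoplus_{v<m+\ell}F_v .\qedhere
\]
\end{proof}

\section{The classification of thick ideals}

We recall some standard facts~\cite{Neeman}. Let $\mathcal{T}$ be a thick subcategory of compact objects in a compactly generated stable $\infty$-category, and let $\mathcal{L}$ be the localizing subcategory that it generates. Every compact object in $\mathcal{L}$ belongs to $\mathcal{T}$, and every object of $\mathcal{L}$ is a filtered colimit of objects of $\mathcal{T}$. The inclusion of $\mathcal{L}$ has a right adjoint $\Gamma$, which preserves colimits and so commutes with smashing with spectra.

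For a thick ideal $\cI$ of $\cF$, put $t_\cI(x)=\min_{F\in\cI}t_F(x)$. This function is admissible by Lemma~\ref{admissible}: conditions (A1) and (A2) pass to minima, and (A3) follows by choosing $F\in\cI$ with $t_F(\infty)=t_\cI(\infty)$.

\begin{lem}\label{bounded}
Let $\cI$ be a thick ideal of $\cF$ containing $R_{d+1}$. A finite functor $F$ lies in $\cI$ if and only if $t_F(v)\geq t_\cI(v)$ for $0\leq v\leq d$.
\end{lem}

\begin{proof}
The condition is clearly necessary. Assume that it holds, and let $\mathcal{L}$ be the localizing subcategory of $\Fun(\Vect,\Sp)$ generated by $\cI$. It is closed under smashing with arbitrary functors, since $\cF$ generates $\Fun(\Vect,\Sp)$. It suffices to show that $F\in\mathcal{L}$.

Let $F_{\geq v}$ be the left Kan extension of the restriction of $F$ to spaces of dimension at least $v$. It agrees with $F$ in those dimensions and vanishes in lower ones. The functor $F_{\geq d+1}$ lies in the localizing subcategory generated by the $R_m$ with $m>d$. Hence it lies in $\mathcal{L}$ by Lemma~\ref{shiftlemma}(2). It remains to treat the quotients $F_{\geq v}/F_{\geq v+1}$ for $v\leq d$.

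Evaluation at $\kk^v$ identifies the functors vanishing outside dimension $v$ with $\Sp^{B\Aut(v)}$. Let $i$ be the inverse, so that $F_{\geq v}/F_{\geq v+1}\simeq i(F(\kk^v))$. Choose $G\in\cI$ with $t_G(v)\leq t_F(v)$. Then $\mathcal{L}$ contains
\[
G\wedge i(\Sigma^\infty_+\Aut(v))\simeq i(\Aut(v)_+\wedge G(\kk^v)).
\]
The diagonal action on the right is equivalent to the free action on the underlying spectrum of $G(\kk^v)$. By the Hopkins--Smith theorem, the spectrum $F(\kk^v)$ lies in the thick subcategory generated by $G(\kk^v)$. So $\mathcal{L}$ contains $i$ of the free object on $Y\wedge F(\kk^v)$ for every spectrum $Y$. The bar resolution writes the $\Aut(v)$-spectrum $F(\kk^v)$ as a colimit of such free objects, and $i$ preserves colimits. Hence $i(F(\kk^v))\in\mathcal{L}$.
\end{proof}

\begin{thm}[Theorem~\ref{A}]
The assignment $t\mapsto\{F\mid\tau_F\geq t\}$ is a bijection between admissible functions on $\{0,\dots,d\}$ and thick ideals of $\cF_d$ under localized Day convolution. The prime ideals are the $\qq_{v,n}$, with the inclusions listed in the introduction.
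\end{thm}

\begin{proof}
For $v\leq d$ the functor $T^v$ is $d$-polynomial, so $\tau_{P_dF}(v)=\tau_F(v)=t_{\widehat F}(v)$ for all $F\in\cF$. By Theorem~\ref{B},
\[
\tau_{P_d(F\circledast G)}(v)=\max(\tau_F(v),\tau_G(v)).
\]
Hence each $\{F\mid\tau_F\geq t\}$ is a thick ideal, and each $\qq_{v,n}$ is prime. By Theorem~\ref{B} and Lemmas~\ref{admissible} and~\ref{realize}, the functions $\tau_F$ on $\{0,\dots,d\}$, for $F\in\cF_d$, are exactly the admissible ones. In particular the assignment is injective.

Let $\mathcal{J}$ be a thick ideal of $\cF_d$. By Theorem~\ref{input}(4), its preimage under $P_d\colon\cF\to\cF_d$ is a thick ideal for Day convolution. This preimage contains $T^{d+1}$. Theorem~\ref{B} carries it to a thick ideal $\cI$ for the pointwise product which contains $R_{d+1}$. By Lemma~\ref{bounded},
\[
\mathcal{J}=\{F\in\cF_d\mid\tau_F(v)\geq t_\cI(v)\text{ for }0\leq v\leq d\}.
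\]
So the assignment is surjective.

Every proper thick ideal is now a finite intersection of ideals $\qq_{v,n}$. A prime which contains a finite intersection of thick ideals contains one of them, so every prime is some $\qq_{v,n}$.

Finally, consider the least admissible function $t$ with $t(v)\geq m$. It takes the value $m$ at those $u\leq v$ for which $\ell$ divides $v-u$. If $(\kk,p)=(\RR,2)$, it takes the value $m-1$ at those $u\leq v$ for which $v-u$ is odd. It vanishes elsewhere. As $t$ is realized, $\qq_{v,m}\subseteq\qq_{u,n}$ holds if and only if $t(u)\geq n$. This is the stated criterion, and it shows that the primes are distinct.
\end{proof}

\section{Functors of unbounded degree}

Let $\cP$ be a prime ideal of $(\cF,\wedge)$. By the Hopkins--Smith theorem, the constant functors in $\cP$ form the category $\cC_n$ for a unique $n$ with $1\leq n\leq\infty$. We say that $\cP$ \emph{lies over} $n$. We call $\cP$ \emph{generic} if it contains neither $T$ nor any $R_m$.

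The formulas at the start of Section~3 show that each $\pp_{x,n}$ is a prime lying over $n$, and that it is generic exactly when $x\in\mathbb{Z}/\ell$.

\begin{lem}\label{nongeneric}
A prime $\cP$ which lies over $n$ and is not generic equals $\pp_{x,n}$ for some $x\in\NN\cup\{\infty\}$.
\end{lem}

\begin{proof}
If $T\in\cP$, then $\cP$ contains $\thick(T^j\mid j\geq1)$, and hence the fibre of $F\to P_0F$ for every $F\in\cF$. So $F\in\cP$ if and only if $P_0F\in\cC_n$. That is, $\cP=\pp_{\infty,n}$.

Otherwise $\cP$ contains some $R_m$. Since $R_0$ is the unit, there is $v$ with $R_v\notin\cP$ and $R_{v+1}\in\cP$. By primality and Lemma~\ref{shiftlemma}(3),
\[
F\in\cP\iff F\wedge R_v\in\cP\iff F(\kk^v)\wedge R_v\in\cP\iff F(\kk^v)\in\cC_n .
\]
Thus $\cP=\pp_{v,n}$.
\end{proof}

To treat generic primes, we compare a homogeneous functor with the underlying spectrum of its derivative. Put $F^\sharp=F\oplus\sh F$ if $\kk=\RR$, and $F^\sharp=F$ otherwise. If $\rho$ denotes the standard representation of $\Aut(j)$, then
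\begin{equation}\label{twist}
\sh H(\Theta)\simeq H(\Theta\wedge S^\rho).
\end{equation}
Smashing with $S^{\pm\rho}$ preserves compact objects. So every finite homogeneous functor is the shift of a finite homogeneous functor.

\begin{lem}\label{nilpotence}
Let $\Theta$ be a compact object of $\Sp^{B\Aut(j)}$ with underlying spectrum $X$, and put $F=H(\Theta)$.
\begin{enumerate}
\item $F^\sharp\in\langle X\rangle$.
\item Some smash power of $T^j\wedge X$ lies in $\langle F^\sharp\rangle$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The spectrum $X$ is finite. Let $\Gamma$ be the right adjoint associated to $\thick(X)\subseteq\Sp$, and write $\Gamma\mathbb{S}$ as a filtered colimit of spectra $X_\alpha\in\thick(X)$. The map $\Gamma\mathbb{S}\wedge\Theta\to\Theta$ is an equivalence, because its underlying map is $\Gamma X\to X$. By compactness, $\Theta$ is a retract of some $X_\alpha\wedge\Theta$. So $F$ is a retract of $X_\alpha\wedge F$, and $F^\sharp$ is a retract of $X_\alpha\wedge F^\sharp$.

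(2) Write $A=\Aut(j)$. Let $\Theta^\sharp$ be $\Theta\oplus(\Theta\wedge S^\rho)$ if $\kk=\RR$, and $\Theta$ otherwise. It is compact, and $H(\Theta^\sharp)\simeq F^\sharp$ by~\eqref{twist}. Put $Z=A_+\wedge\Theta$. This is the free $A$-spectrum on $X$, so it is compact and $H(Z)\simeq T^j\wedge X$.

Evaluate the relation $R_j\in\thick(T^0,\dots,T^j)$ at $\kk^j$, remembering the action of $A$. This shows that $\Sigma^\infty_+A$ lies in the thick subcategory of $\Sp^{BA}$ generated by the spheres $S^{i\rho}$ for $0\leq i\leq j$. The representation $\ell\rho$ admits an invariant complex structure. By the Thom isomorphism, $MU\wedge S^{\ell\rho}$ is therefore a suspension of $MU$ with trivial action. It follows that
\[
MU\wedge Z\in\thick(MU\wedge\Theta^\sharp).
\]
In particular, $MU\wedge Z$ lies in the localizing subcategory generated by $\Theta^\sharp$.

Now let $\Gamma$ be the right adjoint associated to $\thick(\Theta^\sharp)\subseteq\Sp^{BA}$. We have shown that $MU\wedge\Gamma Z\to MU\wedge Z$ is an equivalence. Write $\Gamma Z$ as a filtered colimit of objects of $\thick(\Theta^\sharp)$. By compactness of $Z$, there is a map $Y\to Z$ with $Y\in\thick(\Theta^\sharp)$ such that the unit $Z\to MU\wedge Z$ factors through $MU\wedge Y$. Let $\xi\colon Z\to C$ be the map to the cofibre of $Y\to Z$. Then the composite $Z\to C\to MU\wedge C$ is null.

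Since $Z$ is free on $X$, the map $\xi$ is adjoint to a map $f\colon X\to|C|$ to the underlying spectrum of $C$, and $MU\wedge f$ is null. The nilpotence theorem~\cite[Theorem 1]{DHS} states that a map out of a finite spectrum with this property is smash nilpotent. So $f^{\wedge N}$ is null for some $N$.

By Theorem~\ref{input}(3) we have $|C|\simeq\Hom(T^j,H(C))$, and $H(\xi)\colon T^j\wedge X\to H(C)$ is adjoint to $f$. Hence $H(\xi)^{\wedge N}$ is adjoint to the composite
\[
X^{\wedge N}\xrightarrow{\ f^{\wedge N}\ }\Hom(T^j,H(C))^{\wedge N}\longrightarrow\Hom(T^{jN},H(C)^{\wedge N}),
\]
and so is null. Therefore $(T^j\wedge X)^{\wedge N}$ is a retract of the fibre of $H(\xi)^{\wedge N}$. By the octahedral axiom, this fibre lies in the thick ideal generated by the fibre $H(Y)$ of $H(\xi)$. Finally, $H(Y)\in\thick(F^\sharp)$.
\end{proof}

\begin{lem}\label{generic}
A generic prime $\cP$ which lies over $n$ equals $\pp_{[a],n}$ for some $[a]\in\mathbb{Z}/\ell$.
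\end{lem}

\begin{proof}
No $R_m$ lies in $\cP$, so the splitting of $F\wedge R_m$ in Theorem~\ref{D} gives
\begin{equation}\label{layers}
F\in\cP\iff D_jF\in\cP\text{ for all }j .
\end{equation}
Since $T\notin\cP$, Lemma~\ref{nilpotence} shows that $(D_jF)^\sharp\in\cP$ if and only if the underlying spectrum $|\partial_jF|$ lies in $\cC_n$. As $\sh$ commutes with $D_j$, we conclude that
\begin{equation}\label{sharp}
F^\sharp\in\cP\iff|\partial_jF|\in\cC_n\text{ for all }j .
\end{equation}
The right-hand side depends only on $n$. If $\kk\neq\RR$, there is therefore just one generic prime over $n$, and it is $\pp_{[0],n}$.

Let $\kk=\RR$, and write $\cP^+=\{F\mid\sh F\in\cP\}$, which is again a prime. The operation $(-)^+$ preserves inclusions and interchanges $\pp_{[0],n}$ and $\pp_{[1],n}$. Applying~\eqref{sharp} to $\cP$ and to $\pp_{[0],n}$ gives
\[
\cP\cap\cP^+=\pp_{[0],n}\cap\pp_{[1],n}.
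\]
Being prime, $\cP$ contains one of the two primes on the right. Call that one $\pp$, so that the other is $\pp^+$. In the same way, $\pp$ contains $\cP$ or $\cP^+$. In the first case $\cP=\pp$, as required.

Suppose instead that $\cP^+\subseteq\pp$. Let $F\in\cP$ be homogeneous, and write $F\simeq\sh G$ with $G$ finite. Then $G\in\cP^+\subseteq\pp=(\pp^+)^+$, so $F\in\pp^+$. By~\eqref{layers} we obtain $\pp\subseteq\cP\subseteq\pp^+$. Applying $(-)^+$ to the inclusion $\pp\subseteq\pp^+$ gives $\pp^+\subseteq\pp$. Hence $\cP=\pp$ in this case too.
\end{proof}

\begin{thm}[Theorem~\ref{C}]
The prime ideals of $(\cF,\wedge)$ are the $\pp_{x,n}$. The only coincidence among them is $\pp_{[0],\infty}=\pp_{[1],\infty}$ for $(\kk,p)=(\RR,2)$. The functions $t_F$ are exactly the admissible functions on $\NN\cup\{\infty\}$, and $t\mapsto\{F\mid t_F\geq t\}$ is a bijection from these to the radical thick ideals. The same holds for $(\cF,\circledast)$ with $t_{\widehat F}$ in place of $t_F$.
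\end{thm}

\begin{proof}
Lemmas~\ref{nongeneric} and~\ref{generic} give the list of primes. The index $n$ is determined by the constant functors in the prime. The functors $T$ and $R_m$ distinguish the indices $x\in\NN\cup\{\infty\}$ from each other and from those in $\mathbb{Z}/\ell$. For $\kk=\RR$, Lemma~\ref{parity} distinguishes $\pp_{[0],n}$ from $\pp_{[1],n}$ unless $p=2$ and $n=\infty$. In that case they agree by (A2).

Lemmas~\ref{admissible} and~\ref{realize} identify the functions $t_F$. It follows that distinct admissible functions give distinct ideals, and these ideals are radical because they are intersections of primes.

Conversely, the radical of a thick ideal $\cI$ is the intersection of the primes containing it~\cite[Lemma 4.2]{Balmer}. It therefore consists of those $F$ with $t_F(x)\geq t_\cI(x)$ for all $x\in\NN\sqcup\mathbb{Z}/\ell\sqcup\{\infty\}$. By (A1), the value of $t_F$ at a class $[a]$ is the minimum of its values on that class, and hence the same is true of $t_\cI$. So the conditions indexed by $\mathbb{Z}/\ell$ follow from those indexed by $\NN$. The radical of $\cI$ is thus the ideal attached to the admissible function $t_\cI$.

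Thick ideals, radicals and primes are unchanged on passing to the opposite category. The statement for Day convolution therefore follows from Theorem~\ref{B}.
\end{proof}

\begin{rem}\label{nonradical}
Theorem~\ref{A} shows that every thick ideal of $\cF_d$ is radical, although compact objects need not be dualizable. This fails in unbounded degree. The functor $P_1$ annihilates $\langle T^2\rangle=\thick(T^j\mid j\geq2)$ but not $T$, so $\langle T^2\rangle$ is not radical. The passage to radicals in Theorem~\ref{C} therefore cannot be avoided.
\end{rem}

\begin{thebibliography}{BBPSW}

\bibitem[ABHS]{ABHS}
G.~Arone, T.~Barthel, D.~Heard and B.~Sanders, \emph{The spectrum of excisive functors}, Invent. Math. (2025).

\bibitem[Aro]{Arone}
G.~Arone, \emph{The Mitchell--Richter filtration of loops on Stiefel manifolds stably splits}, Proc. Amer. Math. Soc. 129 (2001).

\bibitem[Bal]{Balmer}
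P.~Balmer, \emph{The spectrum of prime ideals in tensor triangulated categories}, J. Reine Angew. Math. 588 (2005).

\bibitem[BBPSW]{BBPSW}
M.~Barrero, T.~Barthel, L.~Pol, N.~Strickland and J.~Williamson, \emph{The spectrum of global representations for families of bounded rank and VI-modules}, preprint, 2025.

\bibitem[BGH]{BGH}
T.~Barthel, J.~P.~C.~Greenlees and M.~Hausmann, \emph{On the Balmer spectrum for compact Lie groups}, Compos. Math. 156 (2020).

\bibitem[BHK]{BHK}
T.~Barthel, K.~Hilman and N.~Konovalov, \emph{On the universality of multiexcisive functors}, arXiv:2604.02232.

\bibitem[BKT]{BKT}
D.~Barnes, M.~K\k{e}dziorek and N.~Taggart, \emph{A Dwyer--Rezk classification for polynomial functors in Weiss calculus}, arXiv preprint, 2025.

\bibitem[BS]{BS}
P.~Balmer and B.~Sanders, \emph{The spectrum of the equivariant stable homotopy category of a finite group}, Invent. Math. 208 (2017).

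\bibitem[DHS]{DHS}
E.~S.~Devinatz, M.~J.~Hopkins and J.~H.~Smith, \emph{Nilpotence and stable homotopy theory I}, Ann. of Math. 128 (1988).

\bibitem[Hen]{Hendrian}
L.~Hendrian, \emph{Monoidal structures in orthogonal calculus}, Ph.D. thesis.

\bibitem[HS]{HS}
M.~J.~Hopkins and J.~H.~Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998).

\bibitem[KL]{KL}
N.~J.~Kuhn and C.~J.~R.~Lloyd, \emph{Chromatic fixed point theory and the Balmer spectrum for extraspecial 2-groups}, Amer. J. Math. 146 (2024).

\bibitem[Lur]{HA}
J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[Mil]{Miller}
H.~Miller, \emph{Stable splittings of Stiefel manifolds}, Topology 24 (1985).

\bibitem[Nag]{Nagpal}
R.~Nagpal, \emph{FI-modules and the cohomology of modular representations of symmetric groups}, Ph.D. thesis, University of Wisconsin--Madison, 2015.

\bibitem[Nee]{Neeman}
A.~Neeman, \emph{The connection between the K-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ec. Norm. Sup\'er. 25 (1992).

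\bibitem[Rav]{Ravenel}
D.~C.~Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Stud. 128, Princeton University Press, 1992.

\bibitem[SS]{SS}
S.~V.~Sam and A.~Snowden, \emph{GL-equivariant modules over polynomial rings in infinitely many variables}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem[Wei]{Weiss}
M.~Weiss, \emph{Orthogonal calculus}, Trans. Amer. Math. Soc. 347 (1995).

\bibitem[Xu]{Xu}
F.~Xu, \emph{Spectra of tensor triangulated categories over category algebras}, Arch. Math. 103 (2014).

\bibitem[Yag]{Yagita}
N.~Yagita, \emph{On the Steenrod algebra of Morava K-theory}, J. London Math. Soc. 22 (1980).

\end{thebibliography}

\end{document}
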